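\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\KK}{\mathbb K}
\newcommand{\TT}{\mathbb T}
\newcommand{\rX}{\mathcal X}
\newcommand{\rU}{\mathcal U}
\newcommand{\rW}{\mathcal W}
\newcommand{\rN}{\mathcal N}
\newcommand{\rD}{\mathcal D}
\newcommand{\rO}{\mathcal O}
\newcommand{\rI}{\mathcal I}
\newcommand{\sH}{\mathsf H}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\tF}{\widetilde F}
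\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\CHM}{CHM}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Multiplicative McKay correspondence in all dimensions]{Motivic multiplicative McKay correspondence\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fu and Tian proved that the orbifold Chow motive of a Gorenstein orbifold surface is isomorphic, as an algebra object, to the motive of its minimal resolution. We extend this theorem to projective crepant resolutions in any dimension, where quantum corrections must be included. The quantum corrections span a finite-dimensional space of cycles modulo rational equivalence, and their generating series converges. After analytic continuation along a curve, the quantum corrected motive is isomorphic to a deformation of the orbifold motive whose limit is the orbifold motive itself. For semismall resolutions the isomorphism is constant and survives in the limit, which proves the \emph{Motivic Crepant Resolution Conjecture} for all of them.
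\end{abstract}
\maketitle

\section{Introduction}

Let $G\subset\SL(V)$ be a finite group and $Y\to V/G$ a crepant resolution. The McKay correspondence, in the form proved by Batyrev \cite{Bat} and Denef--Loeser \cite{DL}, states that
\begin{equation}\label{eqn:Batyrev}
\dim H^{2i}(Y)=\#\{\text{conjugacy classes of age $i$ in $G$}\}.
\end{equation}
The right hand side is a Betti number of the Chen--Ruan cohomology of $[V/G]$ \cite{ChR}, and one would like to compare the two products. For symplectic $G$ they agree, by Ginzburg--Kaledin \cite{GK}. In general the cup product of $Y$ has to be replaced by a product $\star_q$, a power series in $q$ which counts the contracted rational curves. Ruan's Cohomological Crepant Resolution Conjecture, as revised in \cite{BG,CR}, reads as follows.

\begin{conj}[\cite{Ruan}]\label{conj:CCRC}
Let $\rX$ be a smooth proper Gorenstein orbifold with projective coarse moduli space $X$, and let $Y\to X$ be a projective crepant resolution. After analytic continuation and specialization of $q$, the algebra $(H^*(Y,\C),\star_q)$ is isomorphic to $H^*_{orb}(\rX,\C)$.
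\end{conj}

For surfaces the corrections vanish. In that case Fu and Tian \cite[Theorem 1.2]{FT} proved a much finer statement: $\h(Y)_\C\simeq\h_{orb}(\rX)_\C$ as algebra objects in the category $\CHM_\C$ of complex Chow motives. They suggest that a motivic version of Conjecture \ref{conj:CCRC} holds in every dimension, but observe that it is unclear how to give a meaning to the convergence of $\star_q$ in Chow groups \cite[\S2.4]{FT}.

Our main result settles the convergence and compares the two motives in all dimensions. The notation is explained in \S\ref{sect:CRC}. We write $\star_q=\sum_\beta\Gamma_\beta q^\beta$ with $\Gamma_\beta\in\CH_n(Y^3)$. The deformation of the orbifold product by a combination $t$ of the sectors of age one is denoted by $\bullet_t$, so $\bullet_0$ is the orbifold product. Finally, $D$ is a sufficiently divisible exceptional divisor with $-D$ relatively ample.

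\begin{thm}[Motivic crepant resolution theorem]\label{thm:main}
Let $\rX$ be a smooth proper Gorenstein orbifold of dimension $n$ with projective coarse moduli space $X$. Let $f\colon Y\to X$ be a projective crepant resolution.
\begin{enumerate}[\rm(i)]
\item The classes $\Gamma_\beta$ span a finite-dimensional subspace of $\CH_n(Y^3)$. For any norm on it, there is a constant $c$ with $\|\Gamma_\beta\|\le c^{-D\cdot\beta}$ for all $\beta\ne0$. Thus $\star_q$ converges near the large radius limit.
\item Let $s$ be a coordinate on $\PP^1$. There are a holomorphic germ $q(s)$ at $s=0$, with $q(s)^\beta$ vanishing to order $-D\cdot\beta$, and a holomorphic germ $t(s)$ at $s=\infty$, with $t(\infty)=0$, having the following properties. The series $\bullet_{t(s)}$ converges. Along any path from a small $s\neq0$ to $\infty$ avoiding a certain finite subset of $\C$, the functions $\log q(s)$ and $\star_{q(s)}$ continue meromorphically, up to and including $\infty$. For $s\ne\infty$ close to the endpoint there is an isomorphism of algebra objects in $\CHM_\C$
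\[
\Theta(s)\colon\big(\h(Y)_\C,\star_{q(s)}\big)\xrightarrow{\ \simeq\ }\big(\h_{orb}(\rX)_\C,\bullet_{t(s)}\big),
\]
and $\Theta(s)$ is meromorphic at $\infty$. In particular, the quantum corrected product, transported by $\Theta(s)$, tends to the orbifold product.
\item If $f$ is semismall, then $\Theta(s)$ is constant, $\log q(s)$ and $\star_{q(s)}$ are holomorphic at $\infty$, and
\[
\big(\h(Y)_\C,\star_{q(\infty)}\big)\simeq\h_{orb}(\rX)_\C
\]
as algebra objects in $\CHM_\C$.
\end{enumerate}
\end{thm}

Applying realization functors gives the same statements for Chow rings and cohomology rings. By \eqref{eqn:Batyrev}, $f$ is semismall exactly when $\age(g)=\age(g^{-1})$ for all elements $g$ of the stabilizers. This is the hard Lefschetz condition, under which Bryan and Graber \cite{BG} formulate their conjecture. Without it, an isomorphism depending on the parameter is what \cite{CIT,CR} predict.

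\begin{cor}\label{cor:main}
Keep the above hypotheses.
\begin{enumerate}[\rm(a)]
\item The algebra objects $\h(Y)_\C$ and $\h_{orb}(\rX)_\C$, with their undeformed products, are two fibres of an algebraic family of algebra structures on one Chow motive, over an irreducible base.
\item If $f$ is semismall and $\Gamma_\beta=0$ for all $\beta\ne0$, then $\h(Y)_\C\simeq\h_{orb}(\rX)_\C$ as algebra objects.
\end{enumerate}
\end{cor}

For $n=2$, part (b) is the theorem of Fu and Tian. Its hypotheses also hold for projective symplectic resolutions of symplectic orbifolds (see \cite[\S2.4]{FT} for the vanishing), so it contains the Motivic Hyper-K\"ahler Resolution Conjecture of \cite{FTV}.

Let us say what is not proved. When $f$ is not semismall, we do not exclude that $\log q(s)$, $\Theta(s)$ or its inverse has a pole at $\infty$. In that case the orbifold product is reached only after the change of frame $\Theta(s)$. Moreover, the continuation is performed along a curve, and we do not identify $q(\infty)$, whose coordinates are expected to be roots of unity in case (iii).

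Besides surfaces, the motivic conjecture was proved for generalized Kummer varieties and for Hilbert schemes of abelian and K3 surfaces \cite{FTV,FT2}. Further hyper-K\"ahler cases, due to Nicol, are announced in \cite[Remark 1.3]{FF}. None of these cases has quantum corrections. In cohomology, results with corrections include toric wall-crossings \cite{CIT,CIJ}, transversal singularities of types $A_1$ and $A_2$ \cite{Per}, the equivariant theory of Kleinian singularities \cite{CCIT1,Hu,LP}, and Hilbert--Chow morphisms \cite{Nes}.

The proof places $Y$ and $\rX$ at the two ends of one orbifold $\rW\to X$ with a $\Gm$-action and general fibre $\PP^1$. By localization, the quantum algebras of $Y$ and $\rX$ are two factors of the equivariant quantum algebra of $\rW$. They correspond to the two roots of the quantum relation of $\PP^1$. That relation is irreducible, so \emph{the two factors are Galois conjugate}. Patching over fields turns this conjugacy into an analytic continuation.

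The space $\rW$ is a birational cobordism in the sense of W\l odarczyk \cite{Wl}. Studying such a space by localization and quantum Riemann--Roch is the method of Iritani's blow-up theorem \cite{Ir}, which builds on work of Givental and Brown \cite{Br}. Splitting quantum connections over non-archimedean fields is central to \cite{KKPY}, and Birkhoff factorization is used here as in \cite{CIT}. Our passage to Chow groups is in the spirit of Voisin's universally defined cycles \cite{Vo}.

In \S\ref{sect:local} we reduce identities between cycles to finite-dimensional linear algebra. The conjugacy is proved in \S\ref{sect:conj}, and the theorem in \S\ref{sect:cont}.

\smallskip
\noindent\textbf{Convention :} The ground field is $\C$. Chow groups, K-groups and cohomology have rational coefficients unless otherwise indicated. An orbifold is a separated Deligne--Mumford stack of finite type with trivial generic stabilizer. A smooth orbifold is called Gorenstein if its stabilizers act on the tangent spaces with determinant one. Only even cohomology is used. The \emph{degree} of a class is half of its cohomological degree plus the age of its sector.

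\section{Crepant resolution conjecture}\label{sect:CRC}

We refer to \cite[\S2]{FT} for Chow motives and for the orbifold motive $\h_{orb}(\rX)=\h(I\rX)(-\age)$, where $I\rX$ is the inertia stack. From now on $\rX$ and $Y$ are as in Theorem \ref{thm:main}.

\subsection{Resolution side}
Let $E_1,\dots,E_r$ be the exceptional prime divisors. As $X$ is $\Q$-factorial, they span the dual of $N_1(Y/X)_\Q$, and there is an effective divisor $D=\sum a_iE_i$ such that $-D$ is $f$-ample. Its support is $f^{-1}(X_{sing})$, and $X_{sing}$ is also the stacky locus. After replacing $D$ by a multiple, $Y$ is the blow-up of $\rI=f_*\rO(-D)$ and $\rI\rO_Y=\rO(-D)$. For $\beta\in N_1(Y/X)$ put
\[
\Gamma_\beta=(e_1,e_2,e_3)_*[\overline M_{0,3}(Y,\beta)]^{vir}\in\CH_n(Y^3)=\Hom\big(\h(Y)^{\otimes2},\h(Y)\big).
\]
The quantum corrected product is $\star_q=\sum_\beta\Gamma_\beta q^\beta$, where $q$ belongs to the torus $\TT$ with character lattice $N_1(Y/X)$. The term $\Gamma_0$ is the usual product.

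\subsection{Orbifold side}
We use the twisted stable maps of \cite{AGV}, with the usual identification between the Chow groups of the inertia stack and of its rigidification. A check on an evaluation map means composition with the inversion of $I\rX$. If $t$ is a linear combination of fundamental classes of sectors of age one, put
\[
\bullet_t=\sum_{j\ge0}\frac1{j!}(e_1,e_2,\check e_3)_*\Big(e_4^*t\cdots e_{j+3}^*t\cap[K_{0,j+3}(\rX,0)]^{vir}\Big).
\]
Each term is a morphism $\h_{orb}(\rX)^{\otimes2}\to\h_{orb}(\rX)$.

A holomorphic or meromorphic function with values in a Chow group will always take values in a finite-dimensional subspace.

\section{Proof of Theorem \ref{thm:main} : reduction to linear quotients}\label{sect:local}

\subsection{Families}
By Ito--Reid \cite{IR}, the crepant divisors over a chart $[V/G]$ correspond to the conjugacy classes of age one. The divisor of $g$ is given by the monomial valuation $v_g$ with weights $\alpha_j\in[0,1)$, where the $e^{2\pi i\alpha_j}$ are the eigenvalues of $g$. This valuation does not depend on the local coordinates diagonalizing $g$. Hence each sector of age one of $\rX$ has a \emph{label} $i$, namely the index of its divisor $E_i$. The ideal $\rI$ is defined locally by the inequalities $v_g\ge a_{i(g)}$.

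The \emph{type} $\theta$ of a point is the isomorphism class of the triple consisting of its tangent space $V$, its stabilizer $G$, and the labels of the classes of age one in $G$. Finitely many types occur in $\rX$. Let $\Aut(\theta)$ be the quotient by $G$ of the group of elements of $\GL(V)$ that normalize $G$ and preserve the labels. Let $T$ be a maximal torus of the centralizer of $G$ in $\GL(V)$. It contains the scalars, and it is isogenous to a maximal torus of $\Aut(\theta)$.

\begin{defi}
A \emph{family} is a smooth morphism $\rU\to S$ of relative dimension $n$, from an orbifold with quasi-projective coarse space $U$ to a smooth variety, together with labels on the sectors of age one. We require that the type of every point of every fibre occurs in $\rX$.
\end{defi}

Both $\rX$ and its \emph{models} $[V/G]$ are families over a point. By Luna's slice theorem, every family is \'etale locally on $U$ isomorphic to some $[V/G]\times S$. The inequalities $v_g\ge a_{i(g)}$ define an ideal $\rI$ on $U$, and we denote its blow-up by $Y_\rU$. For a model we write $Y_\theta$. This is a crepant resolution near the origin, by comparison with $Y$, and hence everywhere, by scaling. So each $Y_\rU\to U$ is a crepant resolution, smooth over $S$, and it carries divisors $E_i$ and $D$.

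\subsection{The master space}

\begin{prop}\label{prop:master}
To each family one can attach an orbifold $\rW_\rU\to U$, smooth over $S$, with a $\Gm$-action over $U$, such that:
\begin{itemize}
\item its coarse space is projective over $U$, with a given relatively ample line bundle $\mathcal H$;
\item it contains, as invariant open substacks, $\rU\times(\PP^1\setminus0)$ and the total space $L$ of $\rO(-D)$ on $Y_\rU$;
\item over $U_{reg}$ it is $U_{reg}\times\PP^1$.
\end{itemize}
These data are compatible with isomorphisms, open restrictions and base changes $S'\to S$.
\end{prop}

\begin{proof}
We use frame bundles as in \cite[\S5]{Kr}. Let $x$ be the coordinate on $\PP^1$, and let $B$ be the normalized blow-up of the ideal $(\rI,x)$ in $U\times\PP^1$. The charts of the blow-up of $U\times\A^1$ given by the generators of $\rI$ form $L$. Glue $L$ and $\rU\times(\PP^1\setminus0)$ along $U_{reg}\times\Gm$. This gives a smooth orbifold $\mathcal B^\circ$ whose coarse space is an open subset $j\colon B^\circ\hookrightarrow B$. The complement of $B^\circ$ is finite over $U_{sing}$, so it has codimension at least two.

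The frame bundle of $T_{\mathcal B^\circ/S}$ is affine over $B^\circ$, say equal to $\Spec\mathcal A^\circ$. The $\GL_{n+1}$-isotypic components of $\mathcal A^\circ$ are reflexive, so their direct images under $j$ are coherent. Fix a finite set of irreducible representations whose components generate $\mathcal A^\circ$ for all the models. Let $\mathcal A\subset j_*\mathcal A^\circ$ be the $\rO_B$-algebra generated by the direct images of these components. Then $[\Spec\mathcal A/\GL_{n+1}]\to B$ is a good moduli space, and it restricts to $\mathcal B^\circ\to B^\circ$. In particular it is properly stable.

By \cite[Theorem 2.11]{ER}, a canonical sequence of saturated blow-ups turns this stack into a separated Deligne--Mumford stack. The sequence changes nothing over $B^\circ$, and the resulting coarse space is projective over $B$. Apply functorial resolution of singularities \cite[Chapter 3]{Kol} to obtain $\rW_\rU$.

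Every step commutes with \'etale base change and with products by smooth varieties. Therefore the $\Gm$-action lifts, and $\rW_\rU$ is \'etale locally on $U$ the product of $S$ with the space $\rW_\theta$ of a model. The compatibilities now hold locally. They glue, because an isomorphism of normal separated orbifolds is determined, up to a unique $2$-isomorphism, by its restriction to a dense open subset. Finally, number the blow-ups uniformly by running both algorithms on the disjoint union of $\rU$ and all the models. A fixed combination of their tautological line bundles is relatively ample for the finitely many models, hence for all families. A multiple of it is $\mathcal H$.
\end{proof}

The zero section $Y_\rU\subset L$ and $\rU\times\infty$ are components of the fixed locus. We call them the \emph{ends}, and denote them by $Y$ and $\rX$ in every family. If $\lambda$ is the equivariant parameter, their normal bundles have first Chern classes $\lambda-D$ and $-\lambda$.

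\subsection{Natural correspondences}

\begin{defi}
Let $P_\rU$ be a fibre product over $U$ of copies of $Y_\rU$, $I\rU$ and $I\rW_\rU$. A \emph{natural class} on $P$ is a rule assigning a class $\gamma_\rU\in\CH_*(P_\rU)$ to each family, compatibly with isomorphisms, open restrictions and Gysin pull-backs along maps $S'\to S$. If $\rW$ occurs, we use $\Gm$-equivariant Chow groups and finite sums of homogeneous rules.
\end{defi}

We regard natural classes as multilinear correspondences over $U$, from the first factors to the last. Their composites are natural. So are the divisors introduced above, the Chern classes of the tangent bundles relative to $S$, and restriction to and push-forward from the ends. Genus zero Gromov--Witten correspondences, with or without $\psi$-classes, are natural if we count the curves contracted in $U$ and group them by their degrees on natural divisor classes. Indeed, their moduli spaces are proper over $U$, and virtual classes commute with open restriction and base change.

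For $Z\in\{Y,\rX\}$ let $H_\theta(Z)$ be $H_T^*(Y_\theta)$, respectively $H_T^*(I[V/G])$. It is free over $H^*_T(pt)$, on generators of degree at most $n$. Borel constructions of models are families, so natural correspondences act on these modules.

\begin{prop}[Faithfulness]\label{prop:faithful}
A natural correspondence which involves only $Y$ and $I\rX$, and which acts by zero on the modules $H_\theta$ for all $\theta$, is zero.
\end{prop}

\begin{proof}
Let $\gamma$ be the correspondence. Order the types by increasing $|G|$. Suppose that $\gamma$ vanishes on the families all of whose types precede $\theta$. We show that it still vanishes when the type $\theta$ is also allowed. Write $V=V^G\oplus N$.

\emph{Step 1: the model.} The $T$-equivariant class of $\gamma$ on $[V/G]$ vanishes away from $V^G$. So it comes from a class $\delta\in\CH_*^T(V^G\times P_0)$, where $P_0$ is the product of the central fibres of the factors. For $I\rX$ the central fibre is finite. For $Y$ we denote it by $Y_0$. By Lemma \ref{lemma:Tate} below, $\delta$ is determined by its class in equivariant homology.

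The module $H_*^T(Y_0)$ is free and dual to $H_T^*(Y_\theta)$. The map $H_*^T(V^G\times Y_0)\to H_T^*(Y_\theta)$ is injective by the localization theorem. The same holds for $I\rX$. By the K\"unneth formula, $\delta$ is therefore determined by the action of $\gamma$, and so $\delta=0$.

Since $\Aut(\theta)$-equivariant Chow groups inject into $T$-equivariant ones \cite{EG}, it follows that $\gamma$ vanishes on every $[V/G]$-bundle associated with an $\Aut(\theta)$-torsor, regarded as a family over the base of the torsor.

\emph{Step 2: normal bundles.} Let $B\to S$ be smooth of relative dimension $\dim V^G$. Let $\rN$ be a vector bundle with fibre $N$ over a $G$-gerbe on $B$, of type $\theta$ along the zero section, regarded as a family over $S$. Let $B'$ be the deformation to the normal cone of the diagonal in $B\times_SB$. Pull $\rN$ back to $B'$ by the second projection, and regard the result as a family over $B\times\A^1$ by the first.

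The value of $\gamma$ on this family is a class on $P_\rN\times_BB'$. Restrict it, by the Gysin map of the diagonal section $B\times\A^1\to B'$, to a class on $P_\rN\times\A^1$. Over $1\in\A^1$ the family is a base change of $\rN\to S$, so the restricted class is $\gamma_\rN$. Over $0$ the family is $T_{B/S}\oplus\rN\to B$, so the restricted class is zero by Step 1. Hence $\gamma_\rN=0$. Applying this to Borel constructions, we get the same vanishing equivariantly for the scaling of $\rN$.

\emph{Step 3: the general case.} The locus $B\subset U$ of type $\theta$ is closed, and smooth over $S$. Let $\rD\to S\times\A^1$ be the deformation of $\rU$ to the normal bundle $\rN$ of this locus. It is a family with a $\Gm$-action. Let $\mu$ be the equivariant parameter. By induction, the equivariant class $\gamma_\rD$ comes from a class $\delta\in\CH_*^{\Gm}(P')$, where $P'$ is the part of $P_\rD$ over $B\times\A^1$. Up to sign, $\mu\gamma_\rD$ is the push-forward of $\gamma_\rN=0$. As $P'$ contains all the fixed points, the localization theorem \cite{EG2} shows that a power of $\mu$ kills $\delta$.

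It remains to see that $\CH_*^{\Gm}(P')$ is free over $\Q[\mu]$. \'Etale locally on $B$, the reduced coarse space of $P'$ is $P_0\times B\times\A^1$. Here $\zeta\in\Gm$ acts on $P_0$ through the scalars and on $\A^1$ by $\zeta^{-1}$. Taking limits as $\zeta\to\infty$ gives a filtration of $P'$ by affine bundles $C\to\Sigma$ over the fixed components, which are smooth and proper over $B$. As in \cite[Theorem 6.5]{Kar}, the closure of the graph of $C\to\Sigma$ in $\overline C\times_B\Sigma$ gives a section of the restriction from $\overline C$ to $C$, on all higher Chow groups. The localization sequences therefore split, and $\CH_*^{\Gm}(P')\simeq\bigoplus_\Sigma\CH_*(\Sigma)[\mu]$. Thus $\delta=0$, and restriction to $1\in\A^1$ gives $\gamma_\rU=0$.
\end{proof}

The proof of the next lemma is a K-theoretic form of the window argument of \cite{HL,BFK}.

\begin{lemma}\label{lemma:Tate}
For every type and every $j$, the cycle map $\CH_*^T(Y_0^j)\to H_*^T(Y_0^j)$ is bijective.
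\end{lemma}

\begin{proof}
Write $Y_\theta=V^G\times Y'$, where $Y'$ resolves $N/G$. Let $\Pi$ be a finite group with a homomorphism to $\Aut(\theta)$. Put $\Pi'=\Pi\times\Gm$, with $\Gm$ acting through the scalars. Let $\Sigma$ run through the $\Pi$-orbits of components of the fixed locus of $\Gm$ in $Y'$. The attracting cells of the $\Sigma$ filter $Y'$, and their repelling cells filter $Y_0$. We prove by induction on $|G|$ that all the spaces $K_0^\Pi(\Sigma)$, and hence $G_0^\Pi(Y_0)$, are finite-dimensional. The case $G=1$ is clear.

First, $G_0^{\Pi'}(Y'\setminus Y_0)$ is finite-dimensional. Let $\widetilde G$ be the extension of $\Pi$ by $G$ which acts on $N$. Stratify $N\setminus0$ by the stabilizer $J\subset\widetilde G\times\Gm$. A stratum $S_J$ is open in $N^J$. The pull-back of $Y'$ to it is $S_J\times Y_0''$, where $Y_0''$ is the central fibre of a type with group $J\cap G\ne G$. By induction, and by paving $\PP(N^J)$ with affine spaces, the quotient stack of $S_J\times Y_0''$ by $J/(J\cap G)\times\Gm$ has finite-dimensional $G_0$. Its map to the corresponding stratum of $[(Y'\setminus Y_0)/\Pi']$ is a base change of a finite \'etale cover of varieties, so it is surjective on $G_0$. The assertion follows from the localization sequence.

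Let $N_\Sigma^\pm$ be the positive and negative parts of the normal bundle of $\Sigma$, and let $\eta_\Sigma^\pm$ be the sums of the absolute values of their weights. Since the resolution is crepant, $\eta^+_\Sigma-\eta^-_\Sigma=\dim N>0$. Let $W\subset K_0^{\Pi'}(Y')$ consist of the classes whose restriction to every $\Sigma$ has weights in $[0,\eta_\Sigma^+)$.

A non-zero class supported on $Y_0$ restricts, on the fixed locus $\Sigma$ of the last repelling cell needed to support it, to a non-zero multiple of $\lambda_{-1}(N_\Sigma^{+\vee})$. The extreme weights of such a multiple differ by at least $\eta_\Sigma^+$. Hence $W$ injects into $G_0^{\Pi'}(Y'\setminus Y_0)$.

On the other hand, order the attracting cells starting from the open one, and let $\alpha\in K_0^\Pi(\Sigma)$. Extending $\alpha$ to the closure of its attracting cell gives a class on $Y'$. This class vanishes on the earlier fixed loci. On $\Sigma$ it restricts to $\alpha\cdot\lambda_{-1}(N_\Sigma^{-\vee})$, whose weights lie in $[0,\eta^-_\Sigma]$. By Euclidean division, we can subtract similar classes at the later fixed loci to obtain an element of $W$. So $K_0^\Pi(\Sigma)$ is a subquotient of $W$. This completes the induction.

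Now take $\Pi=1$. A smooth projective complex variety with finite-dimensional rational Chow groups has a motive which is a sum of powers of the Lefschetz motive \cite{Kim,Vi}. Thus $Y_0^j$ is filtered by affine bundles over such varieties, and so are its Borel constructions over products of projective spaces. The lemma follows.
\end{proof}

\subsection{Truncation}\label{subsect:trunc}
Put $\ell=n(n+1)$ and $d=n+\ell$. Let $\m\subset H_T^*(pt)$ be the augmentation ideal. For $Z\in\{Y,\rX\}$ set
\[
\sH_Z=\bigoplus_\theta H_\theta(Z)/\m^{\ell+1},\qquad
\sH_\rW=\bigoplus_\theta H^*_{T\times\Gm}(I\rW_\theta)/(\m^{\ell+1},\lambda-1).
\]
These spaces are finite-dimensional, and $\sH_Z$ is graded in degrees $0,\dots,d$. The equivariant cohomology of $I\rW_\theta$ is a free module, since this stack is smooth and its coarse space is projective over a cone contracted by $T$.

A vector or a multilinear map involving these spaces, with coefficients in any $\Q$-algebra, is called \emph{natural} if it is a linear combination of those induced by natural classes. This is a linear condition defined over $\Q$. A natural map with a natural inverse is called an \emph{equivalence}. We shall use the following facts.
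\begin{enumerate}[(N1)]
\item A bijective natural endomorphism is an equivalence, by the Cayley--Hamilton theorem. If the images of two natural projectors become equivalent over a field extension, then they are already equivalent. Indeed, by Zariski density there are natural bijections in both directions.
\item The homogeneous components of natural maps involving $\sH_Y$ and $\sH_\rX$ are natural. Truncation loses nothing on linear and bilinear maps of degree zero, or on vectors of degree one. By Proposition \ref{prop:faithful}, such natural maps and vectors lift uniquely to natural classes. Evaluation on the family $\rX$ thus turns natural maps of degree zero into morphisms of Chow motives, linearly and compatibly with composition.
\item A natural vector of degree zero in $\sH_Z$ is a multiple of $1$. Indeed, deformation to the normal cone of a point connects $\rX$ with each of its models.
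\end{enumerate}
The $\Gamma_\beta$ are values of natural correspondences of degree zero. So (N2) already gives the finite-dimensionality in Theorem \ref{thm:main}(i).

\section{Proof of Theorem \ref{thm:main} : the two ends are conjugate}\label{sect:conj}

\subsection{Quantum cohomology of the master space}
Let $k=\Q(c_1,\dots,c_r)$, with indeterminates $c_i$, and put
\[
\Lambda_0=k[w][[\eps]],\qquad\Lambda_\infty=k[w^{-1}][[\eps]],\qquad\Lambda=k[w^{\pm1}][[\eps]].
\]
Denote their fraction fields by $F_0$, $F_\infty$ and $F'$. Put $\KK=k((\eps))$ and $F=\KK(w)$. Note that $\Lambda_0\subset\KK[[w]]$.

Let $\kappa=-K_{\rW/U}$. Its restrictions to the ends are $\lambda-D$ and $-\lambda$. Let $\overline E_i\subset\rW$ be the closure of the preimage of $E_i$ in $L$, and fix $m>0$ such that all $m\overline E_i$ have integral degrees on curves. We count the curves contracted in $U$ with the weight
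\[
Q^\beta=\eps^{\mathcal H\cdot\beta}\,w^{\kappa\cdot\beta}\prod_ic_i^{m\overline E_i\cdot\beta}.
\]
Let $A_\infty$ be the free $\Lambda_\infty$-module spanned by the elements $w^{-\deg b}\,b|_{\lambda=1}$, where $b$ runs through the homogeneous truncated equivariant classes on the $I\rW_\theta$. Put $A=A_\infty\otimes\Lambda$. Thus $A=w^{-\age}(\sH_\rW\otimes\Lambda)$; the factor $w^{-\age}$ is a natural operator and absorbs all fractional powers of $w$. By the formula for the virtual dimension, the big quantum product $\star$ at any point $\tau\in\eps wA_\infty$ preserves $A_\infty$.

We use the standard genus zero formalism \cite{Giv,Ts,CCIT2} in its equivariant form. All evaluation maps are proper, so no parameter of $T$ needs to be inverted and all identities can be truncated. For $Z\in\{\rW,Y,\rX\}$, the fundamental solution
\[
M_Z(\tau)a=a+\sum_{(\beta,j)\ne(0,0)}\frac{Q^\beta}{j!}\,\check e_{0*}\Big(\frac{e_1^*a\;e_2^*\tau\cdots e_{j+1}^*\tau}{z-\psi_0}\cap[K_{0,j+2}(Z,\beta)]^{vir}\Big)
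\]
satisfies
\begin{equation}\label{eqn:QDE}
\begin{aligned}
z\partial_\xi\circ M_Z&=M_Z\circ(z\partial_\xi+\xi\star),\\
(zw\partial_w+\kappa)\circ M_Z&=M_Z\circ\big(zw\partial_w+(\kappa+w\partial_w\tau)\star\big).
\end{aligned}
\end{equation}
Here $\partial_\xi$ is the derivative with respect to $\tau$ in the direction $\xi$. To define it on $\rW$, we replace $\tau$ by $\tau+\tau'$, where $\tau'$ is the general element of $wA_\infty$, with formal variables as coordinates.

\subsection{Restriction to the ends}
From now on $Z$ denotes one of the two ends. For a series in $z$, a superscript $i$ denotes the coefficient of $z^i$. A superscript $(j)$ denotes the component of degree $j$.

\begin{prop}\label{prop:loc}
For $\tau\in\eps wA_\infty$ there are $\sigma_Z\in\sH_Z\otimes\Lambda$ and a linear map $R_Z\colon A[[z]]\to\sH_Z\otimes\Lambda[[z]]$ with the following properties. Here $\sH_Z$ carries the big quantum product at $\sigma_Z$, and $\phi_Z(\xi)=\partial_\xi\sigma_Z$.
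\begin{enumerate}[\rm(a)]
\item $R_Z$ intertwines $z\partial_\xi+\xi\star$ with $z\partial_\xi+\phi_Z(\xi)\star$. It also intertwines $zw\partial_w+(\kappa+w\partial_w\tau)\star$ with $zw\partial_w+(\kappa|_Z+w\partial_w\sigma_Z)\star$.
\item $\phi_Z$ is an algebra homomorphism, equal modulo $\eps$ to the restriction to $Z$. Moreover $R_Z^0(a\star b)=\phi_Z(a)\star R_Z^0(b)$, and $R^0_Z(1)$ is a unit.
\item Modulo $\eps$, we have $\sigma_\rX=0$ and $\sigma_Y\in D^2\Q[D]$.
\item If $\tau$ is natural, then so are $\sigma_Z$, $R_Z$ and $\phi_Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Compute $J=zM_\rW(\tau)1|_Z$ by virtual $\Gm$-localization, as in \cite{Br,CCIT2}. By the string equation, $J$ is $z+\tau|_Z$ plus a sum over fixed stable maps which send the marking $0$ to $Z$ and have $\tau$ inserted at the other markings. There are two kinds of such maps.

For the first kind, the component carrying the marking $0$ is not mapped into $Z$. Then $\psi_0$ has non-zero weight, so the contribution is regular at $z=0$. Let $\mathbf t(-z)$ be the sum of $\tau|_Z$ and of these contributions, expanded at $z=0$.

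For the second kind, the marking lies on a maximal connected subcurve mapped into $Z$. Every branch attached to this subcurve is a map of the first kind. Smoothing the attaching node replaces $z$ by $-\psi$ in the contribution of the branch. The subcurve itself contributes the virtual class of $Z$, twisted by the inverse equivariant Euler class of the index of the normal bundle. Hence the Laurent expansion of $J$ at $z=0$ is the point with descendant input $\mathbf t$ on Givental's cone of this twisted theory. (We write the cone in the variable for which it passes through $z$.)

For $Z=\rX$ the normal bundle is trivial, so in genus zero the twisting does not change the cone. Put $\Delta_\rX=1$. For $Z=Y$, the quantum Riemann--Roch theorem \cite{CG} says that the twisted cone is the image of the untwisted one under a multiplication operator $\Delta_Y$. At $\lambda=1$ it has the form
\[
\Delta_Y=e^{-\delta/z}\Delta_+,\qquad\delta\in D^2\Q[D],\quad\Delta_+\in\Q[D][[z]]^\times,
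\]
where $D$ is nilpotent after truncation. Setting $\lambda=1$ is legitimate: by homogeneity, each coefficient of the truncated identities is a Laurent polynomial in $\lambda$.

The untwisted cone is the union of the spaces $zM_Z(\sigma)\sH_Z[[z]]$ \cite{Giv,Ts}. So there are $\sigma_Z$ and a series $v$, regular at $z=0$, with
\[
\Delta_Z^{-1}M_\rW(\tau)1|_Z=M_Z(\sigma_Z)v.
\]
The same holds with $\tau+\tau'$ in place of $\tau$. Define $R_Z(a)=M_Z(\sigma_Z)^{-1}\Delta_Z^{-1}\big(M_\rW(\tau)a|_Z\big)$. Then (a) follows from \eqref{eqn:QDE}. In particular $R_Z(\xi)=(z\partial_\xi+\phi_Z(\xi)\star)v$ is regular at $z=0$.

Modulo $\eps$ and to first order in $\tau'$, we have $M_\rW1=1+\tau'/z$. This gives (c), the value of $\phi_Z$ modulo $\eps$, and the invertibility of $v^0$. Setting $z=0$ in (a) gives the formula in (b). As $v^0$ is a unit, that formula implies that $\phi_Z$ is an algebra homomorphism.

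Suppose that $\tau$ is natural. At each order in $\eps$, the operator $M_\rW(\tau)$ is a rational function of $z$ whose expansion at $\infty$ has natural coefficients. So its expansion at $0$ has natural coefficients too. The class $\sigma_Z$ is determined order by order in $\eps$ by the vanishing of the coefficient of $z^{-1}$ in $v$. This recursion involves only natural operations. Hence $\sigma_Z$ is natural, then $R_Z$, and then $\phi_Z$ by (b).
\end{proof}

\begin{lemma}[Choice of the parameter]\label{lemma:tau}
There is a natural $\tau\in\eps wA_\infty$ such that $\sigma_Z^{(j)}$ has coefficients in $w^{1-j}\Lambda_0$ for both ends and all $j$, and such that the part $t(w)$ of $\sigma_\rX^{(1)}$ on the twisted sectors is divisible by $w$.
\end{lemma}

\begin{proof}
We proceed order by order in $\eps$. At order zero the conditions hold by Proposition \ref{prop:loc}(c). Adding $\eps^i\xi$ to $\tau$ changes $\sigma_Z$ by $\eps^i\xi|_Z$ modulo $\eps^{i+1}$.

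An unwanted term has the form $w^{-a}\alpha$, where $\alpha\in\sH_Z$ is natural of degree $j\le a$, or where $a=0$ and $\alpha$ is a natural locally constant function on the sectors of age one. In the first case let $\iota_Z$ be the inclusion of the end. The class $w^{-a}\iota_{Z*}\alpha$ belongs to $wA_\infty$ and vanishes on the other end. It restricts to $-w^{-a}\alpha$ if $Z=\rX$, and to $w^{-a}(1-D)\alpha$ if $Z=Y$. So these terms can be removed by increasing degree. In the second case, $\alpha$ extends to a natural locally constant function on the sectors of age one of $\rW$. This extension belongs to $wA_\infty$ and vanishes on $Y$.
\end{proof}

Fix such a $\tau$. The scalar $\sigma_Z^{(0)}$ does not affect the product of $\sH_Z$. The components of degree at least two enter polynomially, because they raise the degree. Therefore this product is defined over $F_0$, and it respects the decreasing filtration by degree. By the divisor equation, its part of degree zero evaluates under (N2) to $\bullet_{t(w)}$ for $Z=\rX$, and to $\star_{q(w)}$ for $Z=Y$, where
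\begin{equation}\label{eqn:q}
q(w)^\beta=Q^\beta\exp(\sigma_Y^{(1)}\cdot\beta)=w^{-D\cdot\beta}u(w)^\beta,\qquad u\in\TT(\KK[[w]]).
\end{equation}

\subsection{The conjugacy}
Restriction to a general fibre of $\rW_\theta\to V/G$ maps the $\theta$-summand of $A_\infty\otimes F_\infty$ onto the $\Gm$-equivariant quantum cohomology of $\PP^1$. This is an algebra homomorphism, because Gromov--Witten correspondences are local on $U$. If $p$ is the class of $0\in\PP^1$, the target is
\[
F_\infty[p]\big/\big(p(p-1)-\eps^aw^2e^{\tau_1}\big).
\]
Here $a>0$ is the $\mathcal H$-degree of the fibre, and $\tau_1=\int_{\PP^1}\tau\in\eps\Lambda_\infty$. Both are independent of $\theta$, by (N3).

The discriminant is $w^2(w^{-2}+4\eps^ae^{\tau_1})$. It is \emph{not a square} in $F_\infty$. Indeed, $\Lambda_\infty$ is normal, so a square root of the second factor would have the form $\pm(w^{-1}+\eps^ay+\cdots)$ with $y\in k[w^{-1}]$ and $w^{-1}y=2$, which is impossible. By Weierstrass preparation in $w^{-1}$, the discriminant is the product of a square in $1+\eps\Lambda_\infty$ with a polynomial
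\[
\varrho=1+b_1w+b_2w^2,\qquad b_1,b_2\in\eps k[[\eps]].
\]
Put $\tF=F(\sqrt\varrho)$, and let $\tF_0$, $\tF_\infty$, $\tF'$ be its tensor products over $F$ with $F_0$, $F_\infty$, $F'$. Then $\tF_\infty$ is a field, namely the above quantum cohomology of $\PP^1$. On the other hand $\sqrt\varrho\in\Lambda_0$, so
\[
\tF_0=F_0\times F_0,\qquad\tF'=F'\times F'.
\]
We index the two factors by the ends: $p\equiv1$ modulo $\eps$ for $Y$, and $p\equiv0$ for $\rX$. This gives two embeddings $\tF_\infty\to F'$, also indexed by the ends.

By a \emph{$z$-connection} we mean an operator which in a frame has the form $zw\partial_w+C$, with $C$ a power series in $z$.

\begin{prop}\label{prop:conj}
There are a natural idempotent $e\in A_\infty\otimes\tF_\infty$, with image $A_e$, and a $z$-connection on $A_e[[z]]$, with the following property. After extension of scalars to $F'$ by the embedding indexed by $Z$, the maps $\phi_Z$ and $R_Z$ restrict to equivalences from $A_e$ and $A_e[[z]]$ onto $\sH_Z\otimes F'$ and $\sH_Z\otimes F'[[z]]$. The second one respects the $z$-connections.
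\end{prop}

\begin{proof}
Modulo $\eps$, the algebra $A$ is the equivariant Chen--Ruan ring at $\lambda=1$. There the class $\iota_{Z*}(1/\kappa|_Z)$ is an idempotent whose image restricts isomorphically to $Z$. By Hensel's lemma it lifts to an idempotent $e_Z$ in the subalgebra of natural classes of $A$. By Proposition \ref{prop:loc}(b), $\phi_Z$ kills $1-e_Z$ and maps $e_Z\star A$ isomorphically onto $\sH_Z\otimes\Lambda$. This is an equivalence by (N1), since $e_Z\star\iota_{Z*}$ is a natural bijection in the other direction. It follows that $R_Z$ also restricts to an equivalence.

Fix $\theta$, and work in the $\theta$-summands. The algebra $\sH_Z\otimes F'$ is local, so $e_Z$ is a primitive idempotent over $F'$. The surjection $A_\infty\otimes F_\infty\to\tF_\infty$ gives two conjugate characters of $A_\infty\otimes\tF_\infty$. They determine two conjugate primitive idempotents, which remain primitive over $F'$. The restriction of $e_Z$ to $\PP^1$ is the idempotent indexed by $Z$, as one sees modulo $\eps$. So these two idempotents are $e_Y$ and $e_\rX$. In other words, $e_Y$ and $e_\rX$ are the images of a single element $e$ under the two embeddings.

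We claim that the kernels of $R_Y$ and $R_\rX$ also come from a single submodule over $\tF_\infty$. Work at $\tau+\tau'$. The idempotent $e$ extends uniquely over $\tF_\infty[[\tau']]$. The kernel of $R_Z$ is the graph of a map $\Upsilon=z\Upsilon^1+z^2\Upsilon^2+\cdots$ from the image of $1-e$ to the image of $e$. By Proposition \ref{prop:loc}(a), it is stable under $z\partial_e+e\star$. For $v$ in the image of $1-e$, this means that
\[
\Upsilon v=z\,\Upsilon\big((1-e)\star\partial_e(v+\Upsilon v)\big)-z\,e\star\partial_e(v+\Upsilon v).
\]
This equation determines the $\Upsilon^i$ recursively. It is defined over $\tF_\infty[[\tau']]$, and it is the same for both ends. Setting $\tau'=0$ proves the claim.

The $z$-connection of $\rW$ is defined over $F_\infty$ and preserves this kernel. It thus induces the required $z$-connection on the quotient, which is $A_e[[z]]$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} : analytic continuation}\label{sect:cont}

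\subsection{A rational model}
The field $\tF$ is the function field of a smooth conic with two rational points over $w=0$. Choose a coordinate $s$ on the conic such that the point indexed by $Y$ is $s=0$ and the point indexed by $\rX$ is $s=\infty$. At both points $w$ is a local coordinate.

Write $\sH=\sH_Y$. Let $\omega_Z$ be the part of positive degree of $\kappa|_Z+w\partial_w\sigma_Z$.

\begin{prop}\label{prop:rational}
There are a natural bilinear map $\nu\colon\sH\times\sH\to\sH$ over $\tF$ and a natural endomorphism $C$ of $\sH$ over $\tF[[z]]$ with the following property. For each end there are equivalences $h_Z,g_Z\colon\sH_Z\to\sH$, over $\KK((w))$ and $\KK((w))[[z]]$ respectively, such that at the point indexed by $Z$,
\begin{equation}\label{eqn:model}
\nu(h_Za,\,g_Z^0b)=g_Z^0(a\star b),\qquad zw\partial_wg_Z+Cg_Z=g_Z\circ(\omega_Z\star).
\end{equation}
\end{prop}

\begin{proof}
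We use the patching theorem of Harbater and Hartmann \cite[\S4]{HH} for the two standard affine charts of $\PP^1_k$. It states that $F_0\cap F_\infty=F$ in $F'$. It also states that finite-dimensional $F$-vector spaces are equivalent, by base change, to pairs of finite-dimensional vector spaces over $F_0$ and $F_\infty$ together with an isomorphism over $F'$.

It follows that for any finite-dimensional $F$-algebra $\mathcal R$,
\begin{equation}\label{eqn:factor}
(\mathcal R\otimes F')^\times=(\mathcal R\otimes F_0)^\times\cdot(\mathcal R\otimes F_\infty)^\times.
\end{equation}
Indeed, a unit over $F'$ patches two free modules of rank one, and the resulting $\mathcal R$-module is free because it becomes free over $F_0$. Taking the dual numbers for $\mathcal R$ gives $F'=F_0+F_\infty$. By successive approximation, \eqref{eqn:factor} then holds also for power series in $z$.

Let $\mathsf E$ be the algebra of natural endomorphisms of $\sH$. By Proposition \ref{prop:conj} and (N1), $A_e$ is equivalent to $\sH$ over $\tF_\infty$. Using the other embedding and (N1) again, $\sH_\rX$ is equivalent to $\sH$ over $\Q$. Fix such equivalences. Then $\phi=(\phi_Y,\phi_\rX)$ is a unit of $\mathsf E\otimes\tF'$, and $R=(R_Y,R_\rX)$ is a unit of $(\mathsf E\otimes\tF')[[z]]$. By \eqref{eqn:factor} for $\mathcal R=\mathsf E\otimes\tF$, we can write
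\[
\phi=h^{-1}\phi_\infty,\qquad R=g^{-1}R_\infty,
\]
with $h=(h_Y,h_\rX)$ and $g=(g_Y,g_\rX)$ defined over $\tF_0$, and with $\phi_\infty$ and $R_\infty$ defined over $\tF_\infty$.

Define $\nu$ over $\tF_0$ by the first formula in \eqref{eqn:model}. By Proposition \ref{prop:loc}(b), we also have $\nu(\phi_\infty a,R_\infty^0b)=R_\infty^0(a\star b)$ for $a,b\in A_e$. So $\nu$ is defined over $\tF_0\cap\tF_\infty=\tF$. In the same way, the $z$-connections of the ends transported by $g$ agree with that of $A_e[[z]]$ transported by $R_\infty$. Their common matrix is natural and defined over $\tF[[z]]$. The scalar part of $\kappa|_Z+w\partial_w\sigma_Z$ is the only eigenvalue of this matrix at $z=0$, so it belongs to $\tF$. Subtracting it gives $C$.
\end{proof}

\subsection{Continuation}
The field $\KK$ has the cardinality of $\C$. Fix a field embedding $\KK\hookrightarrow\C$. We apply it only to coefficients of Laurent series in $w$, so no continuity is needed.

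\begin{lemma}\label{lemma:cont}
The Laurent series $g_Z^0$, $h_Z$, $\sigma_Z^{(j)}$ for $j>0$, and the structure constants of $\sH_Z$ converge for small $w\ne0$. Those with $Z=Y$ continue meromorphically along every path to $s=\infty$ that avoids a certain finite subset of $\C$, endpoint included.
\end{lemma}

\begin{proof}
Let $\sigma_Z^+$ be the part of positive degree of $\sigma_Z$. Put $\Psi_Y=w^{-D/z}M_Y(\sigma_Y^+)$ and $\Psi_\rX=M_\rX(\sigma_\rX^+)$. For dimension reasons,
\begin{equation}\label{eqn:Psi}
\Psi_Z=1+\sum_{i=1}^dz^{-i}\Psi_{Z,i},
\end{equation}
where $\Psi_{Z,i}$ raises the degree by at least $i$. Its entries belong to $\KK((w))[\log w]$, and no logarithm occurs for $Z=\rX$. By \eqref{eqn:QDE} and \eqref{eqn:model}, the columns of $\Phi_Z=g_Z\Psi_Z^{-1}$ are flat for $\nabla=w\partial_w+z^{-1}C$.

We first cut $\nabla$ down to finite rank. Let $\mathsf M=\sH\otimes\tF[[z]]$ and $\mathsf L=\sum_{j\geq0}\nabla^j\mathsf M$. At the point indexed by $Z$, consider the lattice
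\[
\mathsf L_Z=g_Z\Big(\bigoplus_iz^{-i}\,\sH_Z^{(i)}\otimes\KK((w))[[z]]\Big).
\]
It is stable under $\nabla$, and it lies between the completions of $\mathsf M$ and $z^{-d}\mathsf M$. Hence $\mathsf L\subset z^{-d}\mathsf M$, and
\[
\mathsf V=z^{-d}\mathsf L/z^{2d+1}\mathsf L
\]
is a connection of finite rank over $\tF=\KK(s)$. At the point indexed by $Z$ it is a subquotient of $z^{-d}\mathsf L_Z/z^{3d+1}\mathsf L_Z$, for which $\Phi_Z$ provides a basis of flat sections. Therefore $\mathsf V$ is regular singular at both points, with unipotent monodromy at $0$ and trivial monodromy at $\infty$. Its formal flat sections at these points converge. They continue along all paths avoiding its singularities, and they are meromorphic at $\infty$. The same is then true of the coefficients of $z^{-d},\dots,z^d$ in $\Phi_Z$.

Now $\Psi_Z$ is the unique matrix polynomial in $z^{-1}$, of degree at most $d$ and with constant term $1$, for which $\Phi_Z\Psi_Z$ is regular at $z=0$. Indeed, if $\Psi'$ is another one, then $\Psi_Z^{-1}\Psi'=g_Z^{-1}\Phi_Z\Psi'$ is a polynomial in $z^{-1}$ with constant term $1$ which is regular at $0$. The condition is a finite linear system in the above coefficients of $\Phi_Z$. By Cramer's rule, $\Psi_Z$ and $g_Z^0$ are rational functions of these coefficients.

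We recover $\sigma_Z^+$ from $\Psi_{Y,1}(1)=\sigma_Y^+-D\log w$ and $\Psi_{\rX,1}(1)=\sigma_\rX^+$; for $Z=Y$ the assertion about the endpoint refers to this combination $\sigma_Y^+-D\log w$. Finally, $h_Z$ is determined by $\nu(h_Za,g_Z^01)=g_Z^0a$, and the product by \eqref{eqn:model}. So all these series are rational functions, over $\tF$, of coordinates of flat sections of $\mathsf V$.
\end{proof}

To be precise, then, it is $\sigma_Y^{(1)}-D\log w$ whose continuation is meromorphic at $s=\infty$. Up to a constant this is $\log q$, by \eqref{eqn:q}. The germs $q(s)$ and $t(s)$ of the theorem are $q(w)$ and $t(w)$.

\subsection{The multiplicative isomorphism}
Fix a path as in Lemma \ref{lemma:cont}, and continue the objects attached to $Y$ to $s=\infty$. Naturality and all algebraic identities persist. Over the field of meromorphic germs at $\infty$, define the equivalences
\[
\widehat\Theta=h_\rX^{-1}h_Y,\qquad\Xi=(g_\rX^0)^{-1}g_Y^0
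\]
from $\sH_Y$ to $\sH_\rX$. The first formula in \eqref{eqn:model} gives $\Xi(a\star b)=\widehat\Theta(a)\star\Xi(b)$. In particular
\begin{equation}\label{eqn:Xi}
\Xi(a)=\widehat\Theta(a)\star\Xi(1).
\end{equation}
So $\Xi(1)$ is a unit, and $\widehat\Theta$ is an isomorphism of algebras. The second formula at $z=0$ gives $\widehat\Theta(\omega_Y)=\omega_\rX$. To obtain a morphism of motives we must still take care of the grading.

\begin{lemma}\label{lemma:filtered}
Both $\widehat\Theta$ and its inverse respect the decreasing filtrations by degree.
\end{lemma}

\begin{proof}
Fix $\theta$. The graded algebra $\big(H_\theta(\rX)\otimes\C((w)),\bullet_{t(w)}\big)$ is reduced. Indeed, it is free over $H_T^*(pt)\otimes\C((w))$, so it suffices to see that its discriminant is not zero. Set $w=0$, and restrict $T$ to the scalars, with equivariant parameter $\mu$. The product is then the one induced on invariants by
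\[
1_x\cdot1_y=\mu^{\age(x)+\age(y)-\age(xy)}1_{xy}\qquad(x,y\in G),
\]
since all the obstruction and normal bundles have weight one (compare \cite{LP}). At $\mu=1$ this is the centre of the group algebra, which is semisimple.

Let $a$ be a homogeneous generator of $H_\theta(Y)$, of degree $i\le n$. Suppose that the lowest component $b$ of $\widehat\Theta(a)$ has degree $i'<i$, and put $j=n+1$. The power $a^{\star j}$ lies in degrees at least $ji$, hence in $\m^{ji-n}\sH_Y$. As $\widehat\Theta$ is linear over $H_T^*(pt)$, the element $\widehat\Theta(a)^{\star j}$ lies in degrees at least $ji-n>ji'$. So the $j$-th power of $b$ for $\bullet_{t(w)}$ vanishes. Since $ji'\le\ell$, it vanishes before truncation as well. This contradicts reducedness.

Thus $\widehat\Theta$ respects the filtrations. By \eqref{eqn:Batyrev} their steps have the same dimensions, so the inverse respects them too.
\end{proof}

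The part $\Theta$ of degree zero of $\widehat\Theta$ is therefore an equivalence, and it is multiplicative for the parts of degree zero of the two products. By (N2) it evaluates to an isomorphism
\[
\Theta(s)\colon\big(\h(Y)_\C,\star_{q(s)}\big)\longrightarrow\big(\h_{orb}(\rX)_\C,\bullet_{t(s)}\big).
\]
This proves Theorem \ref{thm:main}(ii).

\subsection{The semismall case}
Assume that $f$ is semismall. Then $\dim(Y_\rU\times_UY_\rU)\le\dim Y_\rU$ in every family, so natural endomorphisms of $\sH_Y$ have no component of negative degree. By means of $\Theta$, the same holds for all natural linear maps among $\sH_Y$ and $\sH_\rX$. In particular $C^0=g_Z^0(\omega_Z\star)(g_Z^0)^{-1}$ raises the degree strictly.

Take the coefficient of $z$ in the second equation of \eqref{eqn:model}:
\[
w\partial_wg_Z^0+C^1g_Z^0+C^0g_Z^1=g_Z^1\circ(\omega_Z\star).
\]
Denoting parts of degree zero by a bar, we obtain
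\[
w\partial_w\overline{g_Z^0}+\overline{C^1}\;\overline{g_Z^0}=0.
\]
Thus $\overline{g_Y^0}$ and $\overline{g_\rX^0}$ are fundamental solutions of the same differential equation with coefficients in $\C(s)$. Hence $\overline\Xi$ is constant. By \eqref{eqn:Xi}, $\overline\Xi$ is the product of $\Theta$ with the scalar $\overline\Xi(1)$, so $\Theta$ is constant too.

It follows that $\star_{q(s)}$ is holomorphic at $\infty$, and that $\Theta$ identifies its value there with $\bullet_0$. Moreover $w\partial_w\log q$ is the numerical class of $\omega_Y^{(1)}=\Theta^{-1}(w\partial_w\sigma_\rX^{(1)})$, which vanishes at $s=\infty$ by Lemma \ref{lemma:tau}. So $\log q$ is holomorphic there. This proves Theorem \ref{thm:main}(iii).

\subsection{Convergence in all the variables}
So far $\star_q$ is known to converge along the curve \eqref{eqn:q}. This curve is generic. Indeed, the elements
\[
u(0)^\beta=\eps^{\mathcal H\cdot\beta}\prod_ic_i^{mE_i\cdot\beta}\,(1+O(\eps))\in\KK
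\]
are linearly independent over $\Q$, so $u(0)$ is a generic point of $\TT$.

In a suitable rational frame, the connection $\mathsf V$ near $s=0$ has the form $w\partial_w+B(w)$, with $B$ regular and $B(0)$ nilpotent. It has a fundamental solution $P(w)w^{-B(0)}$ with $P(0)=1$. By the proof of Lemma \ref{lemma:cont}, after comparing coefficients of powers of $\log w$, the series $\sigma_Y^{(1)}$ and $\star_{q(w)}$ are rational functions over $\tF$ of the entries of $P$.

Choose a finitely generated $\Q$-algebra $O\subset\KK$ over which $u(0)$, $B$ and these rational functions are defined, and in which the leading coefficients of all denominators are invertible. The solution $P$ depends holomorphically on the complex points of $\Spec O$. Hence $u(w)$ and $\star_{q(w)}$ are jointly holomorphic in such a point and in $w$, near $w=0$.

The map $u(0)\colon\Spec O\to\TT$ is dominant, so it has a local holomorphic section. Along this section, $(u(w),w)$ is a system of local coordinates near $w=0$. Therefore
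\[
\sum_{j\ge0}w^jp_j(u),\qquad p_j(u)=\sum_{-D\cdot\beta=j}\Gamma_\beta u^\beta,
\]
converges to a holomorphic function for small $w$ and for $u$ in some polydisc of $\TT$. By the Cauchy inequalities, the $p_j$ grow at most exponentially in $j$ on a smaller polydisc. As $-D$ is relatively ample, $p_j$ is a Laurent polynomial of degree $O(j)$. By the Bernstein--Walsh inequality, its coefficients also grow at most exponentially. This proves (i), and completes the proof of Theorem \ref{thm:main}. \hfill$\square$

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (b) follows from Theorem \ref{thm:main}(iii), since $\star_q$ is then the usual product.

For (a), let $\mathcal C$ be the Zariski closure of the germ $\star_{q(s)}$ in the finite-dimensional space of natural products of degree zero on $Y$. It is irreducible. It contains the usual product and all continuations of $\star_{q(s)}$. The group $\mathcal G$ of natural automorphisms of degree zero fixing the unit is open in an affine space. So the closure of $\mathcal G\cdot\mathcal C$ is an irreducible variety of algebra structures. Fix $s_1\neq\infty$ close to $\infty$. For $s\ne\infty$ close to $\infty$, the pull-back of $\bullet_{t(s)}$ by $\Theta(s_1)$ belongs to $\mathcal G\cdot\mathcal C$. Letting $s\to\infty$, we see that the closure contains the pull-back of the orbifold product.
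\end{proof}

\end{document}
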